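\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Poisson spacings for superpolynomial sequences]
{Poisson spacings for dilates of superpolynomially growing sequences,
with an application to the Furstenberg sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K06; 11J71; 60G55; 60G42.}
\keywords{Gap distribution, Poisson process, sublacunary sequences}

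\begin{abstract}
Rudnick and Zaharescu showed that almost every dilate of a lacunary sequence
has Poissonian spacings modulo one. We determine how far lacunarity can be
relaxed when no arithmetic or smoothness assumption is made. Let $M(N)$ be the
largest number of the first $N$ terms in an interval $[x,2x)$. The spacings
are Poissonian in measure if $M(N)=o(N)$, and for almost every dilation if
$\sum M(N)/N^2<\infty$. Both conditions are best possible. The almost
everywhere result also holds under the gap condition
$a_{n+1}/a_n\ge 1+(\log\log n)^{1+\varepsilon}/n$, and this fails for
$\varepsilon=0$. In particular, the sequence $2^i3^j\alpha$ has exponentially
distributed gaps for almost all $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the spacings of dilated sequences modulo one. Let
$(a_n)_{n\in\N}$ be a sequence of positive reals with
$\inf_n(a_{n+1}-a_n)>0$. For $\alpha\in\R$ the points
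$a_1\alpha,\dots,a_N\alpha$ cut the torus $\T=\R/\Z$ into arcs of lengths
$\gamma_1,\dots,\gamma_N\ge0$, and the \emph{gap distribution} is
\[
G_N(s,\alpha):=\frac1N\,\#\{i\le N:\ N\gamma_i\le s\}.
\]
We ask when it behaves as it does for independent uniform points, that is, when
\begin{equation}\label{gaplaw}
\lim_{N\to\infty}G_N(s,\alpha)=1-e^{-s}\qquad\text{for all }s>0.
\end{equation}
We measure the growth of the sequence by
\[
M(N):=\sup_{x>0}\#\{n\le N:\ x\le a_n<2x\}.
\]
The sequence is a finite union of lacunary sequences if and only if $M$ is
bounded, while $M(N)\asymp N$ for polynomial sequences. We prove
\eqref{gaplaw} for almost all $\alpha$ whenever
\begin{equation}\label{series}
\sum_{N=1}^\infty\frac{M(N)}{N^2}<\infty,
\end{equation}
and we show that no weaker monotone bound on $M$ has this consequence. If
consecutive ratios are bounded below, then growth as slow as
$n^{(\log\log n)^{1+\varepsilon}}$ is enough.

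Much of the interest in such questions comes from the conjecture of Berry and
Tabor \cite{bt} on the spectra of integrable systems. For $a_n=n^d$, $d\ge2$,
the pair correlation is Poissonian for almost all $\alpha$ by Rudnick and
Sarnak \cite{rs}, but \eqref{gaplaw} is only conjectured; see \cite{rsz}.
Aistleitner, Larcher and Lewko \cite{all} gave a criterion for the pair
correlation of general integer sequences in terms of additive energy. Much less
is known about gaps, since the usual route to \eqref{gaplaw} requires the
correlations of all orders. Rudnick and Zaharescu \cite{rz} computed these for
lacunary integer sequences, and Chaubey and Yesha \cite{cy} for real ones.
Aistleitner, Baker, Technau and Yesha \cite{abty} treated $(\alpha^n)$ and
related nonlinear families. At the other extreme of growth, Lutsko and Technau
\cite{lt} treated $\alpha(\log n)^A$, $A>1$. We know of no published criterion
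for \eqref{gaplaw} which applies to arbitrary sequences of intermediate growth,
or to the sequence $\{2^i3^j\}$.

Under our hypotheses the correlations need not converge
(Theorem \ref{nopair}), so we argue differently. We thin the sequence into
blocks of well separated sizes and expand a product over the blocks. A
martingale argument then reduces the entire local statistics to counts of
pairs. Blocks and martingales are classical in the theory of gap series, see
Berkes \cite{berkes}, and Poisson approximation through conditional
probabilities goes back to Freedman \cite{freedman}. Thinning followed by a
product expansion was used for maximal gaps of lacunary dilates by Stefanescu
\cite{stef}; see Peres and Yang \cite{py} for later work on that problem. To
make blocks independent at the scale $1/N$ around a \emph{fixed} point of $\T$,
one separates them by a power of $N$. Our sequences grow too slowly for this.
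The main observation is that, after averaging over the point, a far smaller
separation suffices. This rests on the pairwise independence of randomly
translated dilates, as used by Alon and Peres \cite{ap}.

It is instructive to compare with the central limit theorem for
$\sum\cos(2\pi a_n\alpha)$. There the critical gap condition, found by Erd\H os
\cite{erdos}, is $a_{n+1}/a_n\ge1+c/\sqrt n$. For \eqref{gaplaw} we locate it
at $1+(\log\log n)/n$, up to a factor $\log\log\log n$ in the numerator which we
have not been able to remove. The conjecture for a fixed polynomial remains
open.

\section{Main Results}

All our positive results hold for a property stronger than \eqref{gaplaw}. For
$t\in\T$ consider the points $N(a_n\alpha-t+k)$, with $n\le N$ and $k\in\Z$.
When $t$ is uniformly distributed, they form a point process on $\R$ with
generating functional
\[
F_N(f,\alpha):=\int_\T\prod_{n\le N}\prod_{k\in\Z}
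\bigl(1-f(N(a_n\alpha-t+k))\bigr)\,dt .
\]
Here $f$ is a \emph{test function}, by which we mean a measurable, compactly
supported function $\R\to[0,1]$.

\begin{defin}[Poissonian spacings]
The sequence $(a_n\alpha)$ has \emph{Poissonian spacings} if
$F_N(f,\alpha)\to\exp(-\int f)$ for every test function $f$.
\end{defin}

This says that the point process converges in distribution to the Poisson
process of intensity one \cite{kall}. It implies \eqref{gaplaw}, as we recall
in Section \ref{pre}. The first result needs only superpolynomial growth.

\begin{thm}\label{measure}
Assume that $M(N)=o(N)$. Then $F_N(f,\cdot)\to\exp(-\int f)$ for every test
function $f$, and $G_N(s,\cdot)\to1-e^{-s}$ for every $s>0$, in Lebesgue measure
on each bounded interval.
\end{thm}

The second result gives convergence almost everywhere.

\begin{thm}\label{count}
Assume \eqref{series}. Then $(a_n\alpha)$ has Poissonian spacings for almost
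all $\alpha$.
\end{thm}

Under a gap condition the sequence may grow much more slowly.

\begin{thm}\label{ratio}
Assume that
\[
\frac{n\,(a_{n+1}/a_n-1)}{\log\log n\cdot\log\log\log n}\longrightarrow\infty .
\]
Then $(a_n\alpha)$ has Poissonian spacings for almost all $\alpha$.
\end{thm}

The next theorem shows to what extent these hypotheses are necessary.

\begin{thm}\label{sharp}
There are increasing sequences of positive integers as follows.
\begin{enumerate}
\item For any $\varepsilon>0$, one with $M(N)\le\varepsilon N$ for large $N$,
such that for some $s>0$ the functions $G_N(s,\cdot)$ do not tend to
$1-e^{-s}$ in measure on $[0,1]$.
\item For any nondecreasing $\psi:\N\to[1,\infty)$ with
$\sum\psi(N)/N^2=\infty$, one with $M\le\psi$, such that \eqref{gaplaw} fails
for almost all $\alpha$.
\item For any $C\ge1$, one with $a_{n+1}/a_n\ge1+C(\log\log n)/n$ for large
$n$, such that \eqref{gaplaw} fails for almost all $\alpha$.
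\end{enumerate}
\end{thm}

Finally, Theorem \ref{ratio} cannot be obtained from the convergence of the
correlation functions.

\begin{thm}\label{nopair}
There is an integer sequence satisfying the hypothesis of Theorem \ref{ratio}
such that, for almost all $\alpha$,
\[
\limsup_{N\to\infty}\frac1N\,\#\bigl\{m\ne n\le N:\
\|(a_m-a_n)\alpha\|\le1/N\bigr\}=\infty .
\]
\end{thm}

Notation: $\|y\|$ is the distance from $y$ to $\Z$, and $e(y)=e^{2\pi iy}$. We
write $|\cdot|$ for the cardinality of a finite set and for Lebesgue measure.
For an interval $I$, the concentric interval of length $k|I|$ is $kI$, and
$\av{h}{I}=|I|^{-1}\int_Ih(\alpha)\,d\alpha$. In Sections
\ref{reduction}--\ref{ratiosec}, constants implied by $\ll$ may depend on the
test function $f$. A further dependence on a parameter $\eta$ is shown by a
subscript, and $c$ denotes positive constants depending on $f$ and $\eta$.

\section{Reduction to statistics of pairs}\label{reduction}

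\subsection{Some prerequisites}\label{pre}
For measurable $u_n,u_n':\T\to[0,1]$ we have
\begin{equation}\label{stable}
\Bigl|\int_\T\prod_n(1-u_n)-\int_\T\prod_n(1-u_n')\Bigr|
\le\sum_n\|u_n-u_n'\|_{L^1}.
\end{equation}
Hence $|F_N(f,\alpha)-F_N(\tilde f,\alpha)|\le\|f-\tilde f\|_{L^1}$, and it is
enough to consider countably many Lipschitz test functions.

For $N>s$ the quantity $F_N(1_{[0,s]},\alpha)$ is the measure of the set of $t$
for which $[t,t+s/N]$ contains no point. Thus
\[
F_N(1_{[0,s]},\alpha)=\sum_i(\gamma_i-s/N)_+
=\int_s^\infty(1-G_N(u,\alpha))\,du .
\]
Since $G_N$ is monotone, $1-G_N$ lies between difference quotients of this
integral. We obtain the following principle.
\begin{itemize}
\item[(P)] For each $\varepsilon>0$ there are $\varepsilon'>0$ and finitely many
Lipschitz test functions such that, for large $N$, the inequalities
$|F_N(f,\alpha)-\exp(-\int f)|\le\varepsilon'$ for these functions imply
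$\sup_{s\ge0}|G_N(s,\alpha)-1+e^{-s}|\le\varepsilon$.
\end{itemize}

From now on $f$ is a fixed nonzero Lipschitz test function supported in
$[-R,R]$. Put $\lambda=\int f$, $\rho=2R+1$, $F_N=F_N(f,\cdot)$ and
$f_N(y)=\sum_kf(N(y+k))$. For $N\ge2\rho$ we have $0\le f_N\le1$,
$\int_\T f_N=\lambda/N$, and
\[
F_N(\alpha)=\int_\T\prod_{n\le N}\bigl(1-f_N(a_n\alpha-t)\bigr)\,dt.
\]
By \eqref{stable}, deleting a point changes this integral by at most
$\lambda/N$, and moving a point by $y$ changes it by $O(|y|)$. Similarly,
\begin{equation}\label{interp}
|F_{N'}(\alpha)-F_N(\alpha)|\ll N'/N-1\qquad(N\le N'\le2N).
\end{equation}

We fix an interval $J$ of length one, viewed as a probability space, and a set
\begin{equation}\label{sep}
A=\{a_1,\dots,a_N\},\qquad a_1\ge1,\quad a_{n+1}-a_n\ge1 .
\end{equation}
The normalization \eqref{sep} can be achieved by rescaling $\alpha$. For
$0<w\le N$ let $\chi_w=(N/w)1_{[0,w/N)}$, as a function on $\T$. For
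$C\subseteq A$ define the variance
\[
\sigma_C(w)=\sigma_C(w,\alpha):=\frac1{N^2}\int_\T
\Bigl|\sum_{a\in C}\bigl(\chi_w(a\alpha-t)-1\bigr)\Bigr|^2dt .
\]
The autocorrelation of $\chi_w$ is
$\varphi_w(y)=\sum_k\frac Nw\bigl(1-\frac Nw|y+k|\bigr)_+$, so that
\begin{equation}\label{ident}
\sum_{a,a'\in C}\varphi_w((a-a')\alpha)=|C|^2+N^2\sigma_C(w,\alpha).
\end{equation}
We also have
\begin{equation}\label{kernel}
\varphi_w(y)\le\frac Nw\,1_{\|y\|\le w/N},\qquad
1_{\|y\|\le w/N}\le\frac{4w}N\,\varphi_{2w}(y)\quad(2w\le N).
\end{equation}

\begin{lem}\label{mean}
For $d\ge1$ and $y>0$ we have $|\{\alpha\in J:\|d\alpha\|\le y\}|\le4y$.
Moreover,
\[
\int_J\sigma_C(w,\alpha)\,d\alpha\le\frac{3|C|}N\Bigl(\frac1w-\frac1N\Bigr).
\]
\end{lem}

\begin{proof}
The first bound holds because $\{d\alpha:\alpha\in J\}$ is covered by at most
$2d$ intervals of length one. For the second, Parseval's identity gives
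\[
\sigma_C(w,\alpha)=N^{-2}\sum_{h\ne0}|\widehat\chi_w(h)|^2
\Bigl|\sum_{a\in C}e(ha\alpha)\Bigr|^2,\qquad
\sum_{h\ne0}|\widehat\chi_w(h)|^2=\frac Nw-1 .
\]
If $\alpha_0$ is the midpoint of $J$, then
$1_J(\alpha)\le\sin^2(\pi(\alpha-\alpha_0))/(4(\alpha-\alpha_0)^2)$. This
majorant has integral $\pi^2/4$, and its Fourier transform vanishes outside
$(-1,1)$. By \eqref{sep} only the diagonal terms survive integration against it.
\end{proof}

The next lemma compares narrow and wide windows on a short range of $\alpha$.

\begin{lem}\label{sweep}
Let $0<w\le w'\le N$ and $\tau>0$. Let $I$ be an interval and $I^\tau$ its
closed $\tau$-neighbourhood. Then
\[
\sum_{\substack{a,a'\in C\\|a-a'|\ge2w'/(N\tau)}}
\int_I\varphi_w((a-a')\alpha)\,d\alpha
\le|I^\tau|\,|C|^2+N^2\int_{I^\tau}\sigma_C(w',\alpha)\,d\alpha .
\]
\end{lem}

\begin{proof}
Let $d\ge2w'/(N\tau)$. Both $\varphi_w(d\alpha)$ and $\varphi_{w'}(d\alpha)$ are
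sums of bumps of mass $1/d$ centred at the points of $d^{-1}\Z$. If a bump of
the first meets $I$, then the concentric bump of the second lies in $I^\tau$.
Hence $\int_I\varphi_w(d\alpha)\,d\alpha\le
\int_{I^\tau}\varphi_{w'}(d\alpha)\,d\alpha$. Sum over the pairs, add the
remaining pairs on the right, and use \eqref{ident}.
\end{proof}

\subsection{Thinning}\label{thin}
Let $0<\eta\le1/(8+\lambda)$. Let $M,g\in\N$ be such that $a_{n+M}\ge2a_n$
whenever $n+M\le N$. Set
\[
Q=2^g,\qquad K=\lceil1/\eta\rceil,\qquad b=(7g+1)M,\qquad\beta=Kb/N,
\]
and assume that
\begin{equation}\label{standing}
\beta\le\eta,\qquad Q\ge\max(16,2\rho,1/\eta),\qquad N\ge2\rho .
\end{equation}
Going through $A$ in increasing order, we alternately discard $b$ elements and
keep a block of $Kb$ elements, until $A$ is exhausted. This produces nonempty
blocks $V_1,\dots,V_r$ with $|V_j|\le\beta N$ and
$1/(4\beta)\le r\le2/\beta$. At most $N/K+b\le2\eta N$ elements are discarded.

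Let $x_0=1$ and $x_j=\max V_j$, so that $\min V_j\ge2Q^7x_{j-1}$. For
$0\le j\le r$ let $\ell_j$ be the largest power of $1/2$ not exceeding
$1/(QNx_j)$. Then
\begin{equation}\label{scales}
a\ell_j\le\frac1{QN},\qquad a\ell_{j-1}\ge\frac{Q^6}N\qquad(a\in V_j).
\end{equation}
Let $\cG_j$ be the partition of $J$ into intervals of length $\ell_j$, and let
$\E_j$ be the corresponding conditional expectation. These partitions are
nested. Put
\[
\lambda_j=\frac{\lambda|V_j|}N,\qquad
S_j(\alpha,t)=\sum_{a\in V_j}f_N(a\alpha-t)-\lambda_j .
\]
A pair $a>a'$ is \emph{close} at $\alpha$ if $\|(a-a')\alpha\|\le\rho/N$. It is
\emph{slow} if $a<(1+Q^{-2})a'$, and \emph{fast} otherwise.

\begin{lem}\label{block}
Let $I\in\cG_{j-1}$ and $w=\min(Q^3,N)$. Let $P_j^{\rm fast}(\alpha)$ be $1/N$
times the number of fast pairs in $V_j$ which are close at $\alpha$. Then
\[
\int_\T\bigl|\av{S_j(\cdot,t)}{I}\bigr|\,dt
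\ll Q^{-3}+\av{\sigma_{V_j}(w)}{3I}^{1/2},\qquad
\av{P_j^{\rm fast}}{I}\ll\beta^2+\av{\sigma_{V_j}(w)}{3I}.
\]
\end{lem}

\begin{proof}
The function $t\mapsto|I|^{-1}\int_If_N(a\alpha-t)\,d\alpha$ is an average of
translates over a range of length $a|I|\ge Q^6/N$. Translating it by at most
$w/N$ changes it by at most $2\lambda Q^{-3}/N$ in $L^1(\T)$. So, at a total
cost $2\lambda Q^{-3}$, we may replace $S_j(\alpha,t)$ by
\[
\int_\T S_j(\alpha,t+v)\chi_w(v)\,dv
=\int_\T f_N(v)\sum_{a\in V_j}\bigl(\chi_w(a\alpha-t-v)-1\bigr)\,dv .
\]
The $L^1$ norm in $t$ of this function is at most
$\lambda\sigma_{V_j}(w,\alpha)^{1/2}$. The Cauchy--Schwarz inequality now gives
the first bound.

A fast pair satisfies $a-a'\ge a/(2Q^2)\ge Q^4/(2N|I|)\ge8w/(N|I|)$. The second
bound follows from \eqref{kernel} and Lemma \ref{sweep}, applied with the widths
$2\rho\le w$ and with $\tau=|I|/4$.
\end{proof}

\subsection{The martingale}

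\begin{prop}\label{mart}
In the setting of Section \ref{thin}, let $\cN$ be any set of pairs $a>a'$ from
$A$. Let $P_j(\alpha)$ be $1/N$ times the number of pairs in $V_j$ which are
close at $\alpha$ and do not belong to $\cN$, and put
\[
\Delta_j=\int_\T|\E_{j-1}S_j(\cdot,t)|\,dt+\E_{j-1}P_j .
\]
Then, outside a subset of $J$ of measure $\ll_\eta|\cN|/N^2+e^{-c/\beta}$,
\[
|F_N-e^{-\lambda}|\ll\eta+\sum_{j\le r}\min(\beta,\Delta_j).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: A recursion.}
Let $\alpha_j$ be the left endpoint of the interval of $\cG_j$ containing
$\alpha$. For $a\in V_j$ put $u_a=f_N(a\alpha_j-t)$, and define
\[
W_j=\prod_{k\le j}\prod_{a\in V_k}(1-u_a),\qquad
\Phi_j=\int_\T W_j\,dt,\qquad U_j=\sum_{a\in V_j}u_a,
\]
with $W_0=1$. By \eqref{scales} each retained point has been moved by at most
$1/(QN)$. Therefore
\begin{equation}\label{approx}
|F_N-\Phi_r|\ll\eta,\qquad
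\int_\T|U_j-\lambda_j-S_j|\,dt\ll\frac{|V_j|}{QN}.
\end{equation}
We have $\Phi_j=(1-\lambda_j)\Phi_{j-1}-X_j+Y_j$, where
\[
X_j=\int_\T W_{j-1}(U_j-\lambda_j)\,dt,\qquad
Y_j=\int_\T W_{j-1}\Bigl(\prod_{a\in V_j}(1-u_a)-1+U_j\Bigr)dt .
\]
With $c_j=\prod_{k>j}(1-\lambda_k)\in[0,1]$ this gives
\[
\Phi_r=\prod_{j\le r}(1-\lambda_j)+\sum_{j\le r}c_j(Y_j-X_j).
\]
Since $\sum\lambda_j=\lambda+O(\eta)$ and $\sum\lambda_j^2\le\lambda^2\beta$,
the product equals $e^{-\lambda}+O(\eta)$. Thus
\begin{equation}\label{three}
|F_N-e^{-\lambda}|\ll\eta+\Bigl|\sum_jc_jX_j\Bigr|+\sum_j|Y_j| .
\end{equation}

\textbf{Step 2: The linear terms.}
The variable $X_j$ is $\cG_j$-measurable, and $|X_j|\le\lambda_j$ because
$\int U_j\,dt=\lambda_j$. For each $t$ the function $W_{j-1}$ is
$\cG_{j-1}$-measurable and lies in $[0,1]$. By \eqref{approx},
\[
\sum_j|\E_{j-1}X_j|\ll Q^{-1}+\sum_j\min(\beta,\Delta_j).
\]
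Azuma's inequality \cite{azuma} states that a sum of martingale differences
bounded by constants $b_j$ exceeds $\eta$ in modulus with probability at most
$2\exp(-\eta^2/(2\sum b_j^2))$. Hence
$|\sum_jc_j(X_j-\E_{j-1}X_j)|\le\eta$ outside a set of measure
$2\exp(-\eta^2/(8\lambda^2\beta))$.

\textbf{Step 3: The remaining terms.}
The bracket in the definition of $Y_j$ is nonnegative, and is bounded both by
$U_j$ and by $\sum_{a>a'}u_au_{a'}$. Moreover $\int u_au_{a'}\,dt\le\lambda/N$,
and this integral vanishes unless
\begin{equation}\label{closej}
\|(a-a')\alpha_j\|\le2R/N .
\end{equation}
By \eqref{scales}, condition \eqref{closej} implies that the pair is close at
$\alpha$. Let $n_j'$ and $n_j''$ count the pairs in $V_j$ satisfying
\eqref{closej} which lie inside and outside $\cN$, respectively. Then
\[
0\le Y_j\le\lambda n_j'/N+Y_j'',\qquad
Y_j'':=\min(\lambda_j,\lambda n_j''/N).
\]
Lemma \ref{mean} gives $\int_J\sum_jn_j'/N\ll|\cN|/N^2$. So
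$\sum_jn_j'/N\le\eta$ outside a set of measure $\ll_\eta|\cN|/N^2$. The
variable $Y_j''$ is $\cG_j$-measurable and satisfies
$\E_{j-1}Y_j''\le\lambda\min(\beta,\Delta_j)$. By Azuma's inequality,
$\sum_j(Y_j''-\E_{j-1}Y_j'')\le\eta$ outside a set of measure $2e^{-c/\beta}$.
Inserting these bounds in \eqref{three} completes the proof.
\end{proof}

\section{Few terms in each dyadic interval. Proof of Theorems \ref{measure}
and \ref{count}.}\label{countsec}

Both theorems follow from an inequality for finite sets.

\begin{prop}\label{weak}
Let $A$ satisfy \eqref{sep}, and suppose that each interval $[x,2x)$ contains
at most $M$ elements of $A$. Then, for every $\eta>0$,
\[
|\{\alpha\in J:\ |F_N(\alpha)-e^{-\lambda}|>\eta\}|\ll_\eta M/N .
\]
\end{prop}

\begin{proof}
It suffices to prove this for small $\eta$, with a deviation $O(\eta)$ in place
of $\eta$. We may assume that $M/N$ is small in terms of $f$ and $\eta$. We have
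$a_{n+M}\ge2a_n$, and \eqref{standing} holds with
$g=\lceil2\log_2(N/M)\rceil$.

Apply Proposition \ref{mart} with $\cN$ the set of slow pairs. Then
$|\cN|\le MN$ and $P_j=P_j^{\rm fast}$. For $w=\min(Q^3,N)$, Lemma \ref{mean}
gives $\int_{3J}\sigma_{V_j}(w)\ll Q^{-3}$; note that the integral vanishes if
$w=N$. By Lemma \ref{block},
\[
\Delta_j\ll\beta^2+\Delta_j',\qquad\text{where }\Delta_j'\ge0\text{ and }
\int_J\Delta_j'\ll Q^{-3/2}.
\]
Since $r\beta^2\le2\eta$, Markov's inequality shows that
$\sum_j\Delta_j\ll\eta$ outside a set of measure
$\ll_\eta rQ^{-3/2}\ll M/N$. Finally $\beta\ll_\eta(M/N)\log(N/M)$, so
$e^{-c/\beta}\ll_\eta M/N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{measure} and \ref{count}]
Theorem \ref{measure} is immediate from Proposition \ref{weak} and
Section \ref{pre}. Now assume \eqref{series}. Fix $\varepsilon\in(0,1/2)$ and
put $N_k=\lfloor(1+\varepsilon)^k\rfloor$. Since $M(N)$ is nondecreasing,
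$\sum_kM(N_k)/N_k<\infty$. Proposition \ref{weak} and the Borel--Cantelli lemma
give $F_{N_k}(\alpha)\to e^{-\lambda}$ for almost all $\alpha$. By
\eqref{interp},
\[
\limsup_{N\to\infty}|F_N(\alpha)-e^{-\lambda}|\ll\varepsilon
\]
almost everywhere. Let $\varepsilon\to0$ along a sequence, and let $f$ and $J$
run through countable families.
\end{proof}

\section{The gap condition. Proof of Theorem \ref{ratio}.}\label{ratiosec}

Under a gap condition the exceptional set is nearly exponentially small in
$N/M$.

\begin{prop}\label{expo}
Let $A$ satisfy \eqref{sep}. Suppose that $3\le\omega\le\sqrt{\log N}$ and
$a_{n+1}\ge(1+\omega/N)a_n$ for all $n<N$. Then, for every $\eta>0$,
\[
|\{\alpha\in J:\ |F_N(\alpha)-e^{-\lambda}|>\eta\}|
\ll_\eta\exp(-c\,\omega/\log\omega).
\]
\end{prop}

A single application of Markov's inequality is too weak here. Instead we show
that regularity of a block in wide windows makes its regularity in narrower
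windows likely, even on a short range of $\alpha$.

\subsection{From wide windows to narrow windows}
Let $A$ be as in Proposition \ref{expo}, let $V\subseteq A$, and let $q\ge2$ be
a power of two with $q^3\le N$. The \emph{$q$-classes} are the sets
$\{a_n\in V:\lceil nq/N\rceil=i\}$, $1\le i\le q$. Each has at most $2N/q$
elements and, if $q\mid q'$, is a union of $q'/q$ of the $q'$-classes. Define
$Z_q=\Sigma_q+B_q$, where
\begin{align*}
\Sigma_q(\alpha)&=q\sum_{C\text{ a }q\text{-class}}\sigma_C(q^3,\alpha),\\
B_q(\alpha)&=\frac1N\,\#\Bigl\{(a_m,a_n)\in V^2:\ 0<|m-n|\le\frac N{q^2},\
\|(a_m-a_n)\alpha\|\le\frac qN\Bigr\}.
\end{align*}
If $C$ is the disjoint union of $C_1,\dots,C_s$, then the Cauchy--Schwarz
inequality gives
\begin{equation}\label{cs}
\sigma_C(w)\le s\sum_{i\le s}\sigma_{C_i}(w).
\end{equation}
From this and Lemma \ref{mean} we get
\begin{equation}\label{Zmean}
\sigma_V(q^3)\le\Sigma_q,\qquad\int_{3J}Z_q\ll1/q .
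\end{equation}

\begin{lem}\label{renew}
Let $p=q^3$ and $p^3\le N$. Let $I$ be an interval with $a|I|\ge p^6/N$ for all
$a\in V$. Then
\[
\av{Z_q}{2I}\ll q^{-1}+\av{Z_p}{3I},
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Call a pair $(a_m,a_n)\in V^2$ \emph{distant} if $|m-n|>N/p^2$. The ratio of its
larger to its smaller element is then at least $1+p^{-2}$, so
$|a_m-a_n|\ge p^4/(2N|I|)$. Apply Lemma \ref{sweep} to the interval $2I$ with
$w'=p^3$ and $\tau=4|I|/p\le|I|/2$. For $C\subseteq V$ and $w\le p^3$ we obtain
\begin{equation}\label{distant}
\Bigl\langle\sum_{(a,a')\in C^2\text{ distant}}\varphi_w((a-a')\alpha)
\Bigr\rangle_{2I}
\le\Bigl(1+\frac4p\Bigr)|C|^2+\frac32N^2\av{\sigma_C(p^3)}{3I}.
\end{equation}

By \eqref{ident},
\[
\Sigma_q=\frac q{N^2}\sum_{C\text{ a }q\text{-class}}
\Bigl(\sum_{a,a'\in C}\varphi_{q^3}((a-a')\alpha)-|C|^2\Bigr).
\]
By \eqref{kernel}, the diagonal contributes at most $q^{-2}$, and the other
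non-distant pairs contribute at most $B_p$. For the distant pairs we use
\eqref{distant}, in which the main term $|C|^2$ cancels, and then \eqref{cs}
with $s=p/q$. This gives
\[
\av{\Sigma_q}{2I}\ll q^{-2}+p^{-1}+\av{B_p+\Sigma_p}{3I}.
\]

The non-distant pairs counted by $B_q$ are also counted by $B_p$. Every other
pair counted by $B_q$ lies in a union $C$ of two consecutive $q^2$-classes.
Such a set $C$ has at most $4N/q^2$ elements and is a union of $2p/q^2$ of the
$p$-classes, and each $p$-class occurs in at most two of these unions. By
\eqref{kernel}, \eqref{distant} with $w=2q$, and \eqref{cs}, these pairs
contribute to $\av{B_q}{2I}$ an amount
\[
\ll\frac q{N^2}\Bigl(\frac{N^2}{q^2}+\frac{N^2}{q^2}\av{\Sigma_p}{3I}\Bigr)
\le q^{-1}+\av{\Sigma_p}{3I}.\qedhere
\]
\end{proof}

\subsection{Counting irregular blocks}

\begin{proof}[Proof of Proposition \ref{expo}]
As before we allow a deviation $O(\eta)$, and assume that $\eta$ is small and
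that $\omega$ is large in terms of $f$ and $\eta$.

\textbf{Step 1: Parameters.}
We use Section \ref{thin} with $M=\lceil N/\omega\rceil$ and
$g=\lceil24\eta^{-1}\log\omega\rceil$. Then $a_{n+M}\ge2a_n$, the conditions
\eqref{standing} hold, and
\[
r\asymp\beta^{-1}\asymp_\eta\frac\omega{\log\omega},\qquad 3gr\le\omega,\qquad
Q^{-1/4}\le\omega^{-2}\le\beta^2 .
\]
Let $L$ be the least integer with $3^L\ge r$, and put $q_l=Q^{3^l}$ for
$0\le l\le L$. Then
\begin{equation}\label{param}
g\ge12L/\eta,\qquad q_L\ge Q^r,\qquad q_L^6\le2^{6\omega}\le N .
\end{equation}
Let $\cG_{j,l}$ be the partition of $J$ into intervals of length
$\ell_{j-1}(q_l/Q)^6$. This length is a power of $1/2$, and is at most $1$ by
\eqref{param}. We have $\cG_{j,0}=\cG_{j-1}$, and $a|I|\ge q_l^6/N$ for
$a\in V_j$ and $I\in\cG_{j,l}$. Write $Z_{j,l}$ for the function $Z_{q_l}$
attached to $V=V_j$. Let $\cB_{j,l}$ be the union of those $I\in\cG_{j,l}$ for
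which
\[
\av{Z_{j,l}}{3I}>q_l^{-1/2}.
\]
By \eqref{Zmean} and Markov's inequality,
\begin{equation}\label{top}
\Bigl|\bigcup_{j\le r}\cB_{j,L}\Bigr|\ll rq_L^{-1/2}\ll2^{-r}.
\end{equation}

\textbf{Step 2: One level.}
Fix $l<L$ and put $H_{j,l}=\cB_{j,l}\setminus\cB_{j,l+1}$. This set is
$\cG_{j,l}$-measurable. If $I'\in\cG_{j,l+1}$ is not contained in
$\cB_{j,l+1}$, then Lemma \ref{renew} gives
\[
\sum_{I\in\cG_{j,l},\ I\subseteq I'}|I|\av{Z_{j,l}}{3I}
\le\int_{2I'}Z_{j,l}\ll\frac{|I'|}{q_l}.
\]
Since $Q$ is large, it follows that the conditional probability of $H_{j,l}$
given $\cG_{j,l+1}$ is everywhere at most $q_l^{-1/3}$.

Let $s=2\cdot3^l$. By \eqref{scales} we have $\ell_{j-1}/\ell_j\ge Q^7$, and
$Q^{7s}\ge q_l^{12}=(q_{l+1}/q_l)^6$. Hence $\cG_{j',l+1}$ refines $\cG_{j,l}$
whenever $j'\ge j+s$. Conditioning successively, we see that any $m$ of the sets
$H_{j,l}$ whose indices $j$ are congruent modulo $s$ have an intersection of
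measure at most $q_l^{-m/3}$.

If $\alpha$ lies in at least $\eta r/L$ of the sets $H_{j,l}$, then at least
$\eta r/(Ls)$ of the indices are congruent modulo $s$. There are at most $2^r$
choices for these indices. By \eqref{param}, the set of such $\alpha$ has
measure at most
\begin{equation}\label{level}
2^rq_l^{-\eta r/(3Ls)}=2^rQ^{-\eta r/(6L)}\le2^{-r}.
\end{equation}

\textbf{Step 3: Conclusion.}
We have $\cB_{j,0}\subseteq\cB_{j,L}\cup\bigcup_{l<L}H_{j,l}$. By \eqref{top}
and \eqref{level}, outside a set of measure $O(L2^{-r})$ the point $\alpha$ lies
in $\cB_{j,0}$ for at most $\eta r$ values of $j$.

Apply Proposition \ref{mart} with $\cN=\emptyset$. The indices of a slow pair
differ by at most $N/Q^2$, so the slow close pairs are counted by $B_Q$. If
$\alpha\notin\cB_{j,0}$, then Lemma \ref{block} and \eqref{Zmean} therefore give
\[
\Delta_j(\alpha)\ll Q^{-1/4}+\beta^2\ll\beta^2.
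\]
Hence $\sum_j\min(\beta,\Delta_j)\ll\eta r\beta+r\beta^2\ll\eta$. The
exceptional sets have total measure $\ll_\eta L2^{-r}+e^{-c/\beta}$, which
proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratio}]
For large $N$ put $n_0=\lceil\sqrt N\rceil$ and
\[
\omega=\min\Bigl(\sqrt{\log N},\
\tfrac12\inf_{n>n_0}n(a_{n+1}/a_n-1)\Bigr).
\]
Proposition \ref{expo} applies to $\{a_{n_0+1},\dots,a_{n_0+N}\}$. Replacing
this set by $\{a_1,\dots,a_N\}$ changes $F_N$ by $O(N^{-1/2})$. The hypothesis
gives $\omega/(\log\omega\cdot\log\log N)\to\infty$. So, for each $\eta>0$ and
all large $N$,
\[
|\{\alpha\in J:|F_N(\alpha)-e^{-\lambda}|>\eta\}|\le(\log N)^{-2}.
\]
This is summable along $N_k=\lfloor(1+\varepsilon)^k\rfloor$, and we finish as
in the proof of Theorem \ref{count}.
\end{proof}

\section{Counterexamples. Proof of Theorems \ref{sharp} and \ref{nopair}.}

We use arithmetic progressions, whose dilates form clusters when $\alpha$ has an
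unusually good rational approximation. The same mechanism underlies Bourgain's
example for pair correlations in the appendix of \cite{all}.

For $H\in\N$ and $0<\delta\le1/(2H)$ let
\[
E(H,\delta)=\{y\in\T:\ \|qy\|\le\delta\text{ for some integer }1\le q\le H\}.
\]
The arcs of radius $\delta/q$ around the reduced fractions with denominator
$q\le H$ have disjoint interiors. Hence, with Euler's function $\phi$,
\begin{equation}\label{farey}
|E(H,\delta)|\ge2\delta\sum_{q\le H}\frac{\phi(q)}q\gg\delta H .
\end{equation}

\begin{lem}\label{bc}
Suppose that $\delta_kH_k\le1/2$ and $\sum_k\delta_kH_k=\infty$. If each integer
$D_k$ is large enough in terms of the preceding ones, then for almost all
$\alpha$ we have $D_k\alpha\in E(H_k,\delta_k)$ for infinitely many $k$.
\end{lem}

\begin{proof}
Let $E_k=\{\alpha\in\T:D_k\alpha\in E(H_k,\delta_k)\}$. Then $\sum|E_k|=\infty$
by \eqref{farey}. For $j<k$, Parseval's identity shows that
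$|E_j\cap E_k|\to|E_j||E_k|$ as $D_k\to\infty$. So we may assume that
$|E_j\cap E_k|\le|E_j||E_k|+2^{-j-k}$. The Kochen--Stone inequality \cite{ks}
gives
\[
|\limsup_kE_k|\ge\limsup_{n\to\infty}
\frac{(\sum_{k\le n}|E_k|)^2}{\sum_{j,k\le n}|E_j\cap E_k|}=1.\qedhere
\]
\end{proof}

In each construction the terms $a_n$ with $2^k\le n<2^{k+1}$ are the elements of
$D_kC_k$, where $C_k$ is a set of $2^k$ positive integers. We take $D_k$ at
least twice as large as all earlier terms, and large enough for
Lemma \ref{bc}. The parameters $H_k,\delta_k$ need only be defined for large
$k$. Put $N_k=2^{k+1}-1$. If at least $\theta N_k$ of the first $N_k$ points lie
within $\theta/(4N_k)$ of another one, then
\begin{equation}\label{fail}
G_{N_k}(\theta/4,\alpha)\ge\theta/2,\qquad\text{whereas}\qquad
1-e^{-\theta/4}\le\theta/4 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
We start with (2). Let $L_k$ be the largest power of two not exceeding
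$\min(\psi(2^k),2^k)$. Then $L_k$ is nondecreasing and $\sum L_k2^{-k}=\infty$.
In particular $L_k\ge2$ for large $k$. Take
\[
C_k=\{4^jL_k+u:\ 0\le j<2^k/L_k,\ 0\le u<L_k\}.
\]
The sequence is a union of progressions, and an interval $[x,2x)$ meets at most
one of them. Hence $M\le\psi$. Let $H_k=L_k/2$ and $\delta_k=1/(8N_k)$. If
$q\le H_k$ and $x\in C_k$, then $x+q$ or $x-q$ belongs to $C_k$. Thus
$D_k\alpha\in E(H_k,\delta_k)$ implies \eqref{fail} with $\theta=1/2$, and
Lemma \ref{bc} proves (2).

For the other parts, let $\omega_k\le2^k$ be a power of two, put
$m_k=2^k/\omega_k$, and take
\begin{equation}\label{float}
C_k=\{2^iu:\ 0\le i<\omega_k,\ m_k\le u<2m_k\}.
\end{equation}
An interval $[x,2x)$ contains at most $m_k$ elements of $C_k$, and
\begin{equation}\label{floatratio}
\frac{a_{n+1}}{a_n}\ge1+\frac1{2m_k}\ge1+\frac{\omega_k}{2n}
\qquad(2^k\le n<2^{k+1}).
\end{equation}

For (1), let $\omega_k=\omega\ge1/\varepsilon$ be constant for large $k$. Then
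$M(N)\le\varepsilon N$ for large $N$. Put $\theta=1/(2\omega)$, $H_k=m_k/2$ and
$\delta_k=\theta/(4N_k)$. The elements with $i=0$ show that \eqref{fail} holds
whenever $D_k\alpha\in E(H_k,\delta_k)$. By \eqref{farey}, the measure of this
event is bounded below independently of $k$.

For (3), take $2C\log k\le\omega_k<4C\log k$ for large $k$. The gap condition
follows from \eqref{floatratio}. Let $i_k=\lfloor\frac12\log_2k\rfloor$. The
number of elements of $C_k$ with $i<i_k$ is $i_km_k\ge\theta N_k$, for some
$\theta=\theta(C)\in(0,1)$. Put
\[
H_k=2^{-i_k-1}m_k,\qquad\delta_k=\theta/(4N_k).
\]
If $x$ is one of these elements and $q\le H_k$, then one of $x\pm2^{i_k}q$
belongs to $C_k$. Hence $2^{i_k}D_k\alpha\in E(H_k,\delta_k)$ implies
\eqref{fail}. Since $\delta_kH_k\gg_C1/(\sqrt k\log k)$, Lemma \ref{bc} applies
to the multipliers $2^{i_k}D_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nopair}]
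Use \eqref{float} with $\omega_k\asymp(\log k)^2$. By \eqref{floatratio} the
hypothesis of Theorem \ref{ratio} holds. Let $s_k\asymp k^{1/3}$ be a power of
two, and put $H_k=m_k/(2s_k)$ and $\delta_k=1/(s_kN_k)$. Then
$\sum\delta_kH_k=\infty$. By Lemma \ref{bc}, for almost all $\alpha$ there are
infinitely many $k$ with $\|qD_k\alpha\|\le\delta_k$ for some $q\le H_k$. For
each $u\in[m_k,2m_k)$, one choice of sign puts all of
$u\pm q,\dots,u\pm s_kq$ in this range. This gives at least $m_ks_k$ ordered
pairs at distance at most $1/N_k$, and $m_ks_k/N_k\gg s_k/\omega_k\to\infty$.
\end{proof}

\section{Application to the Furstenberg sequence and to other examples}

Furstenberg \cite{furst} proved that $\{2^i3^j\alpha\}$ is dense modulo one for
every irrational $\alpha$. For almost all $\alpha$, Philipp \cite{philipp}
proved a law of the iterated logarithm for its discrepancy. We can now describe
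the sequence at the scale of the mean spacing.

\begin{cor}
Let $(a_n)$ enumerate, in increasing order, the integers composed of finitely
many given primes $p_1,\dots,p_d$. Then $(a_n\alpha)$ has Poissonian spacings,
and satisfies \eqref{gaplaw}, for almost all $\alpha$.
\end{cor}

\begin{proof}
We have $N\gg(\log a_N)^d$. Once the exponents of $p_2,\dots,p_d$ are fixed, at
most one term lies in a given interval $[x,2x)$. Hence
$M(N)\ll(1+\log a_N)^{d-1}\ll N^{1-1/d}$, and Theorem \ref{count} applies.
\end{proof}

Theorem \ref{ratio} gives the same conclusion for every sequence with
$a_{n+1}/a_n\ge1+n^{-\gamma}$, where $\gamma<1$. It also applies to the integer
parts of $\exp((\log n)^{1+\varepsilon})$ and of
$n^{(\log\log n)^{1+\varepsilon}}$, taken for large $n$. For polynomial growth
we get an approximate statement.

\begin{cor}
For every $\varepsilon>0$ there are $C,c>0$ such that, for all real
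$\vartheta\ge3$ and all $N\ge\exp(\vartheta^2)$, the gap distribution of
$(n^\vartheta\alpha)$ satisfies
\[
\Bigl|\Bigl\{\alpha\in[0,1]:\ \sup_{s\ge0}|G_N(s,\alpha)-1+e^{-s}|>\varepsilon
\Bigr\}\Bigr|\le C\exp(-c\,\vartheta/\log\vartheta).
\]
\end{cor}

\begin{proof}
By enlarging $C$ we may assume that $\vartheta$ is large. Since
$(1+1/n)^\vartheta\ge1+\vartheta/N$ for $n\le N$, we may apply
Proposition \ref{expo} with $\omega=\vartheta$ to each of the test functions in
(P).
\end{proof}

\begin{thebibliography}{99}
\bibitem{abty} C. Aistleitner, S. Baker, N. Technau and N. Yesha, \emph{Gap
statistics and higher correlations for geometric progressions modulo one},
Math. Ann. 385 (2023).
\bibitem{all} C. Aistleitner, G. Larcher and M. Lewko, \emph{Additive energy and
the Hausdorff dimension of the exceptional set in metric pair correlation
problems}, with an appendix by J. Bourgain, Israel J. Math. 222 (2017).
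\bibitem{ap} N. Alon and Y. Peres, \emph{Uniform dilations}, Geom. Funct. Anal.
2 (1992).
\bibitem{azuma} K. Azuma, \emph{Weighted sums of certain dependent random
variables}, T\^ohoku Math. J. 19 (1967).
\bibitem{berkes} I. Berkes, \emph{On the asymptotic behaviour of
$\sum f(n_kx)$}, Z. Wahrsch. Verw. Gebiete 34 (1976).
\bibitem{bt} M. V. Berry and M. Tabor, \emph{Level clustering in the regular
spectrum}, Proc. Roy. Soc. London A 356 (1977).
\bibitem{cy} S. Chaubey and N. Yesha, \emph{The distribution of spacings of
real-valued lacunary sequences modulo one}, Mathematika 68 (2022).
\bibitem{erdos} P. Erd\H os, \emph{On trigonometric sums with gaps}, Magyar Tud.
Akad. Mat. Kutat\'o Int. K\"ozl. 7 (1962).
\bibitem{freedman} D. Freedman, \emph{The Poisson approximation for dependent
events}, Ann. Probab. 2 (1974).
\bibitem{furst} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal
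sets, and a problem in Diophantine approximation}, Math. Systems Theory 1
(1967).
\bibitem{kall} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed.,
Springer, 2002, Chapter 16.
\bibitem{ks} S. Kochen and C. Stone, \emph{A note on the Borel--Cantelli lemma},
Illinois J. Math. 8 (1964).
\bibitem{lt} C. Lutsko and N. Technau, \emph{Full Poissonian local statistics of
slowly growing sequences}, Compos. Math. 161 (2025).
\bibitem{py} Y. Peres and B. Yang, \emph{Maximal gaps for dilated lacunary
integer sequences}, arXiv:2606.28860.
\bibitem{philipp} W. Philipp, \emph{Empirical distribution functions and strong
approximation theorems for dependent random variables. A problem of Baker in
probabilistic number theory}, Trans. Amer. Math. Soc. 345 (1994).
\bibitem{rs} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of
fractional parts of polynomials}, Comm. Math. Phys. 194 (1998).
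\bibitem{rsz} Z. Rudnick, P. Sarnak and A. Zaharescu, \emph{The distribution of
spacings between the fractional parts of $n^2\alpha$}, Invent. Math. 145 (2001).
\bibitem{rz} Z. Rudnick and A. Zaharescu, \emph{The distribution of spacings
between fractional parts of lacunary sequences}, Forum Math. 14 (2002).
\bibitem{stef} E. Stefanescu, \emph{The dispersion of dilated lacunary
sequences, with applications in multiplicative Diophantine approximation},
arXiv preprint, 2024.
\end{thebibliography}
\end{document}
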